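\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks

\def\rr{{\mathbb R}}
\def\zz{{\mathbb Z}}
\def\ee{{\mathbb E}}
\def\rnm{{\rr^n\times\rr^m}}
\def\cm{{\mathcal M}}
\def\ca{{\mathcal A}}
\def\cd{{\mathcal D}}
\def\ce{{\mathcal E}}
\def\la{\langle}
\def\ra{\rangle}
\def\ls{\lesssim}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{rem}{Remark}[section]
\newtheorem{defn}{Definition}[section]
\numberwithin{equation}{section}

\begin{document}

\title{\Large\bf Fefferman--Stein and Two-Weight Inequalities for
Anisotropic Strong Maximal Operators
\footnotetext{\hspace{-0.35cm}{\it 2020 Mathematics Subject Classification}.
Primary 42B25; Secondary 42B35, 60G42.
\endgraf{\it Key words and phrases.} product space, expansive dilation,
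strong maximal operator, Fefferman--Stein inequality, two-weight
inequality, two-parameter martingale, Bellman function.}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{center}
\begin{minipage}{12cm}\small
\noindent{\bf Abstract.}
Let $\cm_s$ be the strong maximal operator on $\rnm$ associated with two
expansive dilations. We prove that, for every $p\in(1,\infty)$ and every
weight $w$,
$$\int(\cm_sf)^p\,w\le C\int|f|^p\,\cm_sw,$$
with $C$ independent of $w$. No Muckenhoupt, doubling or Tauberian
condition is assumed. This solves the Fefferman--Stein problem for the
strong maximal operator in two parameters, including the classical case
of rectangles in the plane. More generally, the two-weight $\ca_r$
condition alone implies that $\cm_s$ is bounded from $L^p_v$ to $L^p_w$ for
all $p>r$, and this range cannot be enlarged. As applications, we obtain
the optimal dependence of the $L^p_w$ norm of $\cm_s$ on the $\ca_r$
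constant for $r<p$, and a vector-valued inequality. The proof applies a
quartic Bellman function to a process which is a supermartingale in one
parameter and a submartingale in the other.
\end{minipage}
\end{center}

\section{Introduction}\label{s1}

Much of harmonic analysis on product spaces depends on the strong maximal
operator $\cm_s$, the supremum of averages over rectangles whose two sides
are dilated independently. Jessen, Marcinkiewicz and Zygmund \cite{jmz}
found its behavior on Lebesgue spaces, and C\'ordoba and Fefferman
\cite{cf75} explained this behavior by a covering lemma. The operator is
indispensable in the product Hardy space theory of Gundy and Stein
\cite{gs} and of Chang and Fefferman \cite{cf80}. Bownik, Li, Yang and Zhou
\cite{blyz} developed a weighted version of that theory for a pair of
expansive dilations. Their atomic decomposition uses scalar and
vector-valued bounds for $\cm_s$ with product Muckenhoupt weights; see
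\cite[Proposition 2.2]{blyz}. These bounds are obtained by applying a
one-parameter theorem once in each variable.

In one parameter, the theory reaches far beyond Muckenhoupt weights. For
the Hardy--Littlewood maximal operator $\cm$, Fefferman and Stein
\cite{fs} proved that
\begin{equation}\label{e1.1}
\int(\cm f)^p\,w\le C_p\int|f|^p\,\cm w,\qquad p\in(1,\infty),
\end{equation}
for every weight $w$. Muckenhoupt \cite{mu} showed that the two-weight
$\ca_r$ condition on a pair $(w,v)$ gives the weak type $(r,r)$ of $\cm$, and
hence its boundedness from $L^p_v$ to $L^p_w$ for all $p>r$. Both results
rest on the disjointness of maximal cubes.

Maximal rectangles are not disjoint, and iteration does not give the
analogue of \eqref{e1.1}. It puts an iterated maximal function of $w$ on the
right-hand side, and this can be much larger than $\cm_sw$. For example, if
$w$ approximates the length measure on the diagonal of the plane, then
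$\cm_sw(x)\ls|x_1-x_2|^{-1}$ uniformly, while the iterated maximal function
tends to infinity. The question is therefore whether
\begin{equation}\label{e1.2}
\int(\cm_sf)^p\,w\le C_p\int|f|^p\,\cm_sw,\qquad p\in(1,\infty).
\end{equation}
Lin \cite{lin} proved \eqref{e1.2} in the plane for weights in the product
class $\ca_\infty$, and P\'erez \cite{pe} treated general bases under an
assumption of the same nature. Mitsis \cite{mi} and Luque and Parissis
\cite{lp} obtained $L\log L$ type endpoint versions, again for $\ca_\infty$
weights. The two-weight bump theorems of P\'erez \cite{pe} and of Liu and
Luque \cite{ll} impose a Tauberian condition on $w$. Saito and Tanaka
\cite{st} allowed arbitrary weights in the plane, at the price of replacing
$\cm_sw$ by $\cm_s(\cm w)$. To the best of our knowledge, \eqref{e1.2} for
arbitrary $w$ has remained open even in the plane. The assumptions on $w$
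come from the covering lemma: the selected rectangles cover the level set
only after an enlargement, whose $w$-measure must then be controlled.

In this paper we prove \eqref{e1.2} for all weights, on $\rnm$ with any two
expansive dilations. It is the case $r=1$, $v=\cm_sw$ of our main result,
Theorem \ref{t5.1}, which states that
\begin{equation}\label{e1.3}
\|\cm_sf\|_{L^p_w}\le C\,[w,v]_{\ca_r}^{1/p}\,\|f\|_{L^p_v},
\qquad 1\le r<p<\infty.
\end{equation}
Here $[w,v]_{\ca_r}$ is the two-weight Muckenhoupt constant over rectangles.
Conversely, boundedness from $L^p_v$ to $L^p_w$ forces
$[w,v]_{\ca_p}<\infty$. So the critical exponent of a pair of weights is
determined by the Muckenhoupt conditions, as in one parameter. We point out
two limits of the result. The proof is for two factors, and we do not
settle the case of three or more. We also do not obtain the $L\log L$
endpoint form of \eqref{e1.2}. The rest of the paper is arranged as follows.

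Section \ref{s2} collects the notation for dilations, weights and
two-parameter martingales, together with the adjacent dyadic systems of
Hyt\"onen and Kairema \cite{hk}.

In Section \ref{s3}, we introduce a function $B$ of two real variables and
bound its mixed second difference from below along any pair of nonnegative
two-parameter martingales; see Proposition \ref{p3.1}. We use $B$ in the
manner of the Bellman function method of Nazarov and Treil \cite{nt}. The
idea of localizing a two-parameter energy identity by a second harmonic
function or martingale goes back to Gundy and Stein \cite{gs}, Brossard
\cite{br} and Merryfield \cite{me}; see also Rey \cite{re}.

Section \ref{s4} contains the central estimate, Theorem \ref{t4.1}. We
label each point by the pair of levels $(a,b)$ at which the maximal
function is attained. At the level $(s,t)$, we keep only the part of $w$
whose labels satisfy $a\ge s$ and $b\le t$. The directions of these two
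inequalities are the key point. The usual choice is $a\ge s$, $b\ge t$, which
leads to the box sums of Carleson's counterexample \cite{ca} and of
potential theory on the bi-tree \cite{ampvz}. With that choice, a double
summation by parts produces a product of two drifts with the wrong sign.
With opposite directions this term can be discarded, and no covering lemma
is needed.

In Section \ref{s5}, we deduce \eqref{e1.3} by splitting a set according to
the size of $v$. Section \ref{s6} contains \eqref{e1.2} and two further
applications.

We close with some conventions. The letter $C$ stands for a positive
constant that may change at each occurrence. It may depend on the
dilations, the exponents and the regularity constant $K$ below, but never
on the functions, the weights or the length of a filtration. We write
$X\ls Y$ if $X\le CY$. The indicator of a set $E$ is $\chi_E$, the average of
$f$ over $E$ is $\la f\ra_E$, and $w(E)\equiv\int_Ew$. We agree that
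$0\cdot\infty=0$ and $1/\infty=0$.

\section{Preliminaries}\label{s2}

A real $n\times n$ matrix $A$ is an {\it expansive dilation} if all its
eigenvalues have modulus greater than $1$. By \cite[Lemma 2.2]{bo}, there
is an open ellipsoid $\Delta$, centered at the origin, with $|\Delta|=1$ and
$\Delta\subset A\Delta$. Put $B_k\equiv A^k\Delta$. The sets $x+B_k$ are
called {\it dilated balls}. Let $\rho(0)\equiv0$ and
$\rho(x)\equiv|\det A|^k$ for $x\in B_{k+1}\setminus B_k$. Then $\rho(x-y)$ is a
quasi-metric whose balls are the dilated balls, and with Lebesgue measure
it makes $\rr^n$ a space of homogeneous type.

From now on, $A_1$ and $A_2$ are expansive dilations on $\rr^n$ and $\rr^m$.
A {\it rectangle} is a product of a dilated ball for $A_1$ and a dilated
ball for $A_2$. The {\it strong maximal function} of a measurable function
$f$ on $\rnm$ is
$$\cm_sf(x)\equiv\sup_{R\ni x}\la|f|\ra_R,$$
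where $R$ runs over all rectangles. If $n=m=1$ and $A_1=A_2=2$, it is
pointwise comparable to the classical strong maximal function in the plane.

\begin{defn}\label{d2.1}
A {\it weight} is a nonnegative locally integrable function. Let $w$ be a
weight and let $v$ be measurable with values in $(0,\infty]$. Define
$$[w,v]_{\ca_r}\equiv\sup_R\,\la w\ra_R\,\la v^{-1/(r-1)}\ra_R^{r-1}
\quad\text{for } r\in(1,\infty),$$
and $[w,v]_{\ca_1}\equiv\sup_R\la w\ra_R\|v^{-1}\|_{L^\infty(R)}$. We
abbreviate $[w,w]_{\ca_r}$ to $[w]_{\ca_r}$.
\end{defn}

By H\"older's inequality, $[w,v]_{\ca_r}$ is nonincreasing in $r$. We write
$\|f\|_{L^p_v}\equiv(\int|f|^pv)^{1/p}$.

The next lemma is \cite[Theorems 2.2 and 4.1]{hk} applied to
$(\rr^n,\rho,dx)$, with comparisons of diameters converted into comparisons
of measures.

\begin{lem}\label{l2.1}
Let $A$ be an expansive dilation on $\rr^n$. There exist $K\ge2$ and
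finitely many systems of Borel sets, called cubes, with the following
properties.

{\rm(i)} Each system is a sequence, indexed by the generation $k\in\zz$, of
countable partitions of $\rr^n$ into cubes of positive finite measure. Each
partition refines the preceding one, and $|Q|\le K|Q'|$ whenever $Q'$ is a
child of $Q$.

{\rm(ii)} Each cube $Q$ lies in a dilated ball of measure at most $K|Q|$.

{\rm(iii)} Each dilated ball $B$ lies in a cube, from one of the systems, of
measure at most $K|B|$.
\end{lem}

A {\it dyadic grid} $\cd$ is the set of products $Q_1\times Q_2$, where $Q_i$
runs through one of the systems for $A_i$. There are finitely many grids,
and we use the same $K$ for both factors. Let $\cm_\cd$ be the maximal
operator over $\cd$. Lemma \ref{l2.1} gives
\begin{equation}\label{e2.1}
\cm_sf\le K^2\sum_\cd\cm_\cd f
\end{equation}
and, for all $Q\in\cd$ and $\gamma>0$,
\begin{equation}\label{e2.2}
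\la w\ra_Q\,\la v^{-1/\gamma}\ra_Q^\gamma\le K^{2+2\gamma}\,[w,v]_{\ca_{1+\gamma}}.
\end{equation}
Moreover, $\cm_\cd$ is bounded on $L^2(\rnm)$, by Doob's inequality in each
variable.

\begin{defn}\label{d2.2}
A {\it $K$-regular filtration of length $N$} on a probability space $\Omega$
is a sequence of finite partitions
$\mathcal P_0=\{\Omega\},\mathcal P_1,\dots,\mathcal P_N$, each refining the
preceding one, such that each member of $\mathcal P_{s+1}$ has at least
$1/K$ of the measure of its parent. The members of $\mathcal P_s$ are the
{\it atoms of level $s$}.
\end{defn}

In Sections \ref{s3} and \ref{s4}, we fix two probability spaces
$\Omega_1$, $\Omega_2$ with such filtrations, and $\ee$ denotes expectation.
A {\it cell of level $(s,t)$} is a product of an atom of level $s$ in
$\Omega_1$ and an atom of level $t$ in $\Omega_2$. For an integrable function
$h$ on $\Omega_1\times\Omega_2$, let $h_{s,t}$ be the function equal to
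$\la h\ra_Q$ on each cell $Q$ of level $(s,t)$. Whenever the indices make
sense, set
$$D^1_{s,t}h\equiv h_{s+1,t}-h_{s,t},\qquad
D^2_{s,t}h\equiv h_{s,t+1}-h_{s,t},\qquad
D^{12}_{s,t}h\equiv D^2_{s+1,t}h-D^2_{s,t}h.$$
On a cell of level $(s,t)$, the function $D^1_{s,t}h$ depends only on the
first variable, $D^2_{s,t}h$ depends only on the second, and both have mean
zero. The function $D^{12}_{s,t}h$ has mean zero there in each variable
separately. For $i\in\{1,2,12\}$, put
$$\|D^ih\|_{s,t}\equiv\big[\big(|D^i_{s,t}h|^2\big)_{s,t}\big]^{1/2}.$$
Finally, if $h\ge0$, regularity gives
\begin{equation}\label{e2.3}
h_{s+1,t}\le Kh_{s,t},\qquad h_{s,t+1}\le Kh_{s,t},\qquad
h_{s+1,t+1}\le K^2h_{s,t}.
\end{equation}

\section{A Bellman function}\label{s3}

Fix $q\in(1,2)$ and $\gamma\in(0,\infty)$, and let
$L\equiv25(q+4\gamma)^2/(q-1)$. For $u\ge0$ and $c\in\rr$, define
$$B(u,c)\equiv Lu^q+c\,u^{q+\gamma}+c^2u^{q+2\gamma}+c^4u^{q+4\gamma}.$$

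\begin{lem}\label{l3.1}
{\rm(i)} $B(\lambda u,\lambda^{-\gamma}c)=\lambda^qB(u,c)$ for all $\lambda>0$.

{\rm(ii)} $B$ is convex in $c$. If $c\ge0$ and $cu^\gamma\le1$, then
$u^{q+\gamma}\le\partial_cB\le7u^{q+\gamma}$.

{\rm(iii)} If $u_1,c_1\ge0$ and $c_1u_1^\gamma\le1$, then $B$ is convex on
$[0,u_1]\times[0,c_1]$.
\end{lem}

\begin{proof}
Parts (i) and (ii) are immediate. If $u>0$ and $0\le cu^\gamma\le1$, then
$$\partial_u^2B\ge Lq(q-1)u^{q-2},\qquad\partial_c^2B\ge2u^{q+2\gamma},\qquad
0\le\partial_u\partial_cB\le7(q+4\gamma)u^{q+\gamma-1}.$$
Since $2Lq(q-1)\ge49(q+4\gamma)^2$, the Hessian is positive semidefinite.
Continuity at $u=0$ gives (iii).
\end{proof}

For nonnegative integrable $f$, $h$ and $0\le s,t<N$, let
\begin{align*}
\Box_{s,t}(f,h)\equiv{}&B(f_{s+1,t+1},h_{s+1,t+1})-B(f_{s+1,t},h_{s+1,t})\\
&-B(f_{s,t+1},h_{s,t+1})+B(f_{s,t},h_{s,t}).
\end{align*}
We also need the two quantities
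\begin{align*}
\mathrm P_{s,t}(f)&\equiv f_{s,t}^{q-2}\|D^{12}f\|_{s,t}^2
+f_{s,t}^{q-4}\|D^1f\|_{s,t}^2\|D^2f\|_{s,t}^2,\\
\mathrm Q_{s,t}(f,h)&\equiv f_{s,t}^{q-2+2\gamma}
\big(\|D^1f\|_{s,t}^2\|D^2h\|_{s,t}^2+\|D^2f\|_{s,t}^2\|D^1h\|_{s,t}^2\big).
\end{align*}
Here and below, such expressions are taken to be $0$ where $f_{s,t}=0$.
The point of the next result is that each term on its right-hand side
contains a difference of $f$.

\begin{prop}\label{p3.1}
There exist $\eta\in(0,K^{-2-2\gamma}]$ and $C>0$, depending only on $q$,
$\gamma$ and $K$, with the following property. If $f,h\ge0$ and
$h_{s,t}f_{s,t}^\gamma\le\eta$ on a cell $Q$ of level $(s,t)$, where $s,t<N$,
then on $Q$,
$$\la\Box_{s,t}(f,h)\ra_Q\ge-C\,[\mathrm P_{s,t}(f)+\mathrm Q_{s,t}(f,h)].$$
\end{prop}

\begin{proof}
If $f_{s,t}=0$ on $Q$, both sides vanish. Otherwise, by Lemma
\ref{l3.1}(i), we may assume that $f_{s,t}=1$ on $Q$. We drop the subscripts
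and write $\la\cdot\ra$ and $\|\cdot\|$ for the average and the normalized
$L^2$ norm on $Q$. Set
$$z\equiv(1,h_{s,t}),\quad\alpha\equiv(D^1f,D^1h),\quad
\beta\equiv(D^2f,D^2h),\quad\delta\equiv(D^{12}f,D^{12}h).$$
The quantity to be estimated is
$$\Theta\equiv\la B(z+\alpha+\beta+\delta)-B(z+\alpha)-B(z+\beta)+B(z)\ra.$$
Put
\begin{align*}
e&\equiv\|D^{12}f\|+\|D^1f\|\|D^2f\|+\|D^1f\|\|D^2h\|+\|D^1h\|\|D^2f\|,\\
\mu&\equiv\|D^{12}h\|+\|D^1h\|\|D^2h\|.
\end{align*}
It suffices to show that $\Theta\ge-Ce^2$. We require
$5K^{2+2\gamma}\eta\le1$ from the start. The constants below do not depend
on $\eta$.

{\it Case I. One of $|D^1f|$, $|D^2f|$, $|D^{12}f|$ exceeds $1/8$ somewhere
on $Q$.} By regularity, the norm of that function is at least $1/(8K)$. By
\eqref{e2.3}, the four arguments of $B$ in $\Theta$ lie in
$[0,K^2]\times[0,K^2\eta]$, where $B$ is convex. Jensen's inequality in the
second variable gives
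$\la B(z+\alpha+\beta+\delta)\ra\ge\la B(z+\alpha)\ra$. On this rectangle we
also have
$$B(z')-B(z)-\nabla B(z)\cdot(z'-z)\le C|z'-z|^2.$$
Indeed, this follows from Taylor's formula if the first coordinate of $z'$
is at least $1/2$, and from boundedness otherwise. As $\la\beta\ra=0$, we
obtain $\Theta\ge-C\|\beta\|^2$. By symmetry, $\Theta\ge-C\|\alpha\|^2$.

If $\|D^1f\|\ge1/(8K)$, then $\|\beta\|\ls\|D^1f\|\|\beta\|\ls e$. If
$\|D^2f\|\ge1/(8K)$, then likewise $\|\alpha\|\ls e$. If
$\|D^{12}f\|\ge1/(8K)$, then $\|\beta\|\ls1\ls e$. Thus $\Theta\ge-Ce^2$ in
each situation.

{\it Case II. All three functions are at most $1/8$ on $Q$.} Then the points
$z+\sigma\alpha+\tau\beta+\xi\delta$ with $\sigma,\tau,\xi\in[0,1]$ lie in
$[1/2,3/2]\times[-5K^2\eta,5K^2\eta]$. On this set the derivatives of $B$ of
order at most four are bounded, and for some $\kappa=\kappa(q,\gamma)>0$,
\begin{equation}\label{e3.1}
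\partial_c^2B\ge4\kappa,\qquad\partial_c^4B\ge8\kappa,\qquad
|\partial_c^3B|\le C\eta.
\end{equation}
With $z^\ast\equiv z+\alpha+\beta$, write
$\Theta=\mathrm I_1+\mathrm I_2+\mathrm I_3$, where
\begin{align*}
\mathrm I_1&\equiv\la B(z^\ast+\delta)-B(z^\ast)-\nabla B(z^\ast)\cdot\delta\ra,
\qquad\mathrm I_2\equiv\la\nabla B(z^\ast)\cdot\delta\ra,\\
\mathrm I_3&\equiv\la B(z^\ast)-B(z+\alpha)-B(z+\beta)+B(z)\ra.
\end{align*}
Taylor's formula gives
$$\mathrm I_1=\int_0^1(1-\xi)\,\la B''(z^\ast+\xi\delta)[\delta,\delta]\ra\,d\xi.$$
Since $\delta$ is orthogonal to all functions of a single variable, we may
replace $\nabla B(z^\ast)$ in $\mathrm I_2$ by
$\nabla B(z^\ast)-\nabla B(z+\alpha)-\nabla B(z+\beta)+\nabla B(z)$. Hence
$$\mathrm I_2=\int_0^1\!\!\int_0^1
\la B'''(z+\sigma\alpha+\tau\beta)[\alpha,\beta,\delta]\ra\,d\sigma\,d\tau.$$
Next, $\alpha$ and $\beta$ are independent and have mean zero. So the
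function $\varphi(\sigma,\tau)\equiv\la B(z+\sigma\alpha+\tau\beta)\ra$
satisfies $\partial_\sigma\varphi(0,\tau)=0$ and
$\partial_\tau\varphi(\sigma,0)=0$. Taylor's formula in each variable yields
$$\mathrm I_3=\int_0^1\!\!\int_0^1(1-\sigma)(1-\tau)\,
\la B''''(z+\sigma\alpha+\tau\beta)[\alpha,\alpha,\beta,\beta]\ra\,d\sigma\,d\tau.$$

Expand the three integrands in coordinates. Each term is a bounded
derivative of $B$ times two factors from the list
$$D^{12}f,\quad D^1f\,D^2f,\quad D^1f\,D^2h,\quad D^1h\,D^2f,\quad
D^{12}h,\quad D^1h\,D^2h.$$
By independence, the first four have norm at most $e$ and the last two have
norm at most $\mu$. The terms involving a derivative in $u$ contain one of
the first four factors, so together they contribute at most $Ce(e+\mu)$ in
absolute value. The three remaining terms are estimated by \eqref{e3.1}.
We get
\begin{align*}
\Theta&\ge2\kappa\|D^{12}h\|^2+2\kappa\|D^1h\|^2\|D^2h\|^2-C\eta\mu^2-Ce(e+\mu)\\
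&\ge(\kappa-C\eta)\mu^2-Ce(e+\mu).
\end{align*}
Choose $\eta$ with $C\eta\le\kappa/2$. Then $\Theta\ge-Ce^2$, and the proof
of Proposition \ref{p3.1} is complete.
\end{proof}

\section{A weighted inequality for two-parameter martingales}\label{s4}

For $f\ge0$, let $Mf\equiv\max_{0\le s,t\le N}f_{s,t}$. This section is
devoted to the following theorem.

\begin{thm}\label{t4.1}
Let $q\in(1,2)$ and $\gamma,\Lambda\in(0,\infty)$. Suppose that $f\in L^q$ and
$w\in L^1$ are nonnegative functions on $\Omega_1\times\Omega_2$ such that
\begin{equation}\label{e4.1}
w_{s,t}\,f_{s,t}^\gamma\le\Lambda\qquad\text{for all }\ 0\le s,t\le N.
\end{equation}
Then
$$\ee[(Mf)^{q+\gamma}w]\le C\Lambda\,\ee f^q,$$
where $C$ depends only on $q$, $\gamma$ and $K$.
\end{thm}

We need two lemmas, which will control the two error terms in Proposition
\ref{p3.1}. For $i=1,2$, put $H^i_{s,t}\equiv f_{s,t}^{q-2}\|D^if\|_{s,t}^2$.

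\begin{lem}\label{l4.1}
If $q\in(1,2)$ and $0\le f\in L^q$, then
$$\sum_{s<N}\ee\max_{t\le N}H^1_{s,t}+\sum_{t<N}\ee\max_{s\le N}H^2_{s,t}
+\sum_{s,t<N}\ee\,\mathrm P_{s,t}(f)\ls\ee f^q.$$
\end{lem}

\begin{proof}
For $u>0$ and $0\le u'\le Ku$, Taylor's formula gives
$$(u')^q-u^q-qu^{q-1}(u'-u)\gtrsim u^{q-2}(u'-u)^2.$$
Take $u=f_{N,t}$ and $u'=f_{N,t+1}$, integrate, and sum over $t$. This gives
\begin{equation}\label{e4.2}
\sum_{t<N}\ee H^2_{N,t}\ls\ee f^q.
\end{equation}

Fix $t<N$ and an atom $J$ of level $t$ in $\Omega_2$, and give $L^2(J)$ its
normalized norm. For $x\in\Omega_1$, let $u_s(x)$ be the value of $f_{s,t}$ on
$\{x\}\times J$, and let $V_s(x)\equiv D^2_{s,t}f(x,\cdot)\in L^2(J)$. Then
$(u_s,V_s)$ is a martingale in $s$, with increments
$(D^1_{s,t}f,D^{12}_{s,t}f)$. By \eqref{e2.3}, it takes values in the cone
$\|V\|\le Ku$. On this cone define $H(u,V)\equiv u^{q-2}\|V\|^2$, with
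$H(0,0)\equiv0$. This function is continuous, and $H(u_s,V_s)=H^2_{s,t}$.

The function $H^{1/q}=u\|V/u\|^{2/q}$ is convex, since $2/q\ge1$. So
$(H^2_{s,t})^{1/q}$ is a submartingale in $s$, and Doob's inequality in $L^q$
gives $\ee\max_sH^2_{s,t}\ls\ee H^2_{N,t}$. Together with \eqref{e4.2}, this
bounds the second sum in the lemma. The first is bounded by symmetry.

For the third sum, let $(u,V)$ and $(u+a,V+d)$ lie in the cone, with $u>0$
and $u+a\le Ku$. Write $(u^\sigma,V^\sigma)\equiv(u+\sigma a,V+\sigma d)$ and
$\theta\equiv2-q\in(0,1)$. For $\sigma\in[0,1)$,
$$\frac{d^2}{d\sigma^2}H(u^\sigma,V^\sigma)=(u^\sigma)^{q-2}
\Big[2\Big\|d-\frac{\theta a}{u^\sigma}V^\sigma\Big\|^2
+\theta(1-\theta)\frac{a^2\|V^\sigma\|^2}{(u^\sigma)^2}\Big]\ge0.$$
If $\sigma\le1/2$, then $u/2\le u^\sigma\le Ku$, and this expression is at
least a constant times $u^{q-2}(\|d\|^2+a^2\|V^\sigma\|^2/u^2)$. Since
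$\|V\|\le\|V^\sigma\|+\|d\|$ and $|a|\le Ku$, we may replace $V^\sigma$ by $V$
in this lower bound. Therefore
$$H(u+a,V+d)-H(u,V)-\nabla H(u,V)\cdot(a,d)
\gtrsim u^{q-2}\|d\|^2+u^{q-4}a^2\|V\|^2.$$
Applied to the martingale above, this gives
$\ee\,\mathrm P_{s,t}(f)\ls\ee H^2_{s+1,t}-\ee H^2_{s,t}$. Summing over $s$ and
$t$ and using \eqref{e4.2} finishes the proof.
\end{proof}

The second lemma concerns a single $K$-regular filtration, with
conditional expectations $\ee_t$.

\begin{lem}\label{l4.2}
Let $\gamma>0$. Let $u_t=\ee_tu$ and $W_t=\ee_tW$ be nonnegative martingales
with $W_tu_t^\gamma\le1$ for all $t$. Let $h^0,\dots,h^{N-1}$ be a monotone
sequence of functions with $0\le h^t\le W$, and set
$d_t\equiv\ee_{t+1}h^t-\ee_th^t$. Then, for every nonnegative adapted
sequence $(H_t)$,
$$\sum_{t<N}\ee\big[H_t\,u_t^{2\gamma}\,\ee_t(d_t^2)\big]\ls\ee\max_tH_t.$$
\end{lem}

\begin{proof}
If $(h^t)$ decreases, it is the difference of the constant sequence $W$ and
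the increasing sequence $W-h^t$. So we may assume that $(h^t)$ increases.
Put $h^N\equiv h^{N-1}$, $\epsilon\equiv1/(1+2\gamma)$, and
$$X_t\equiv(W_tu_t^\gamma)^\epsilon,\qquad Y_t\equiv(\ee_th^t)^2u_t^{2\gamma}.$$
Both sequences take values in $[0,1]$.

Work on an atom of level $t$ where $u_t>0$, and let
$a\equiv u_{t+1}/u_t-1\in[-1,K-1]$. On this interval,
$\sqrt{1+a}\le1+a/2-a^2/C$. Since $\ee_ta=0$ and
$\gamma\epsilon/(1-\epsilon)=1/2$, H\"older's inequality gives
$\ee_tX_{t+1}\le X_t(\ee_t\sqrt{1+a})^{1-\epsilon}$. Hence
\begin{equation}\label{e4.3}
X_t\,\ee_t(a^2)\ls X_t-\ee_tX_{t+1}.
\end{equation}

Next let $c\equiv\ee_th^t$ and $\psi\equiv(1+a)^{2\gamma}$. We have
$0\le c\le W_t$, $|d_t|\le KW_t$, $|\psi-1|\ls|a|$ and
$|\psi-1-2\gamma a|\ls a^2$. Because $h^{t+1}\ge h^t$ and $\ee_td_t=0$,
\begin{align*}
u_t^{-2\gamma}\,\ee_tY_{t+1}&\ge\ee_t[(c+d_t)^2\psi]\\
&=c^2\,\ee_t\psi+\ee_t(d_t^2)+\ee_t[(2cd_t+d_t^2)(\psi-1)]\\
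&\ge c^2+\tfrac12\ee_t(d_t^2)-CW_t^2\,\ee_t(a^2).
\end{align*}
Multiply by $u_t^{2\gamma}$ and use $(W_tu_t^\gamma)^2\le X_t$ and
\eqref{e4.3}. With $\omega_t\equiv u_t^{2\gamma}\ee_t(d_t^2)$, we find that
$$\omega_t\le2(\ee_tY_{t+1}-Y_t)+C(X_t-\ee_tX_{t+1}).$$
On atoms where $u_t=0$, both sides vanish. Summation gives
$\ee_t\sum_{t'\ge t}\omega_{t'}\le C$ for every $t$.

For $\lambda>0$, stop at the first $t$ with $H_t>\lambda$. The last estimate
shows that
$\ee\sum_t\omega_t\chi_{\{H_t>\lambda\}}\ls\ee\chi_{\{\max_tH_t>\lambda\}}$.
Integrating in $\lambda$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t4.1}]
Multiplying $w$ by a constant, we may assume that $\Lambda$ is the number
$\eta$ of Proposition \ref{p3.1}. The proof has four steps.

{\bf Step 1. A double summation by parts.}

Partition $\Omega_1\times\Omega_2$ into sets $G_{a,b}$, $0\le a,b\le N$, such
that $Mf=f_{a,b}$ on $G_{a,b}$. For $0\le a\le N+1$ and $-1\le b\le N$, define
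$$w^{a,b}\equiv w\sum_{a'\ge a}\sum_{b'\le b}\chi_{G_{a',b'}}.$$
Then $0\le w^{a,b}\le w$. This function decreases in $a$, increases in $b$,
and vanishes if $a=N+1$ or $b=-1$. Put
$$\ce(s,a;t,b)\equiv\ee\,B\big(f_{s,t},(w^{a,b})_{s,t}\big).$$

We use three linear functionals acting on functions of $(s,a)$:
\begin{gather*}
S_1\varphi\equiv\sum_{s=0}^N[\varphi(s,s)-\varphi(s,s+1)],\qquad
T_1\varphi\equiv\sum_{s=0}^{N-1}[\varphi(s+1,s+1)-\varphi(s,s+1)],\\
U_1\varphi\equiv\varphi(N,N+1)-\varphi(0,0),
\end{gather*}
and three acting on functions of $(t,b)$:
\begin{gather*}
S_2\varphi\equiv\sum_{t=0}^N[\varphi(t,t)-\varphi(t,t-1)],\qquad
T_2\varphi\equiv\sum_{t=0}^{N-1}[\varphi(t+1,t)-\varphi(t,t)],\\
U_2\varphi\equiv\varphi(N,N)-\varphi(0,-1).
\end{gather*}
Telescoping gives $S_1=T_1-U_1$ and $S_2=U_2-T_2$. Consequently,
\begin{equation}\label{e4.4}
S_1S_2\ce=S_1U_2\ce+U_1T_2\ce-T_1T_2\ce.
\end{equation}

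{\bf Step 2. Show that $S_1S_2\ce\ge\ee[(Mf)^{q+\gamma}w]$.}

Fix $(s,t)$. Let $c_0,c_1,c_2,c_3$ be the averages at level $(s,t)$ of the
nonnegative functions
$$w^{s+1,t-1},\qquad w^{s,t-1}-w^{s+1,t-1},\qquad w^{s+1,t}-w^{s+1,t-1},
\qquad w\chi_{G_{s,t}}.$$
These four functions add up to $w^{s,t}$. Writing $B(c)$ for
$B(f_{s,t},c)$, the $(s,t)$ term of $S_1S_2\ce$ is the expectation of
$$B(c_0+c_1+c_2+c_3)-B(c_0+c_1)-B(c_0+c_2)+B(c_0).$$
By convexity in $c$, we have
$B(c_0+c_1)+B(c_0+c_2)\le B(c_0+c_1+c_2)+B(c_0)$. So, by Lemma
\ref{l3.1}(ii), the displayed expression is at least
$f_{s,t}^{q+\gamma}c_3$. The expectation of this product is
$\ee[(Mf)^{q+\gamma}w\chi_{G_{s,t}}]$. Summing over $(s,t)$ completes this
step.

{\bf Step 3. Show that $S_1U_2\ce+U_1T_2\ce\ls\ee f^q$.}

Let $f^\ast\equiv\max_sf_{s,N}$. Since $\ce(s,a;0,-1)$ does not depend on
$a$, Lemma \ref{l3.1}(ii) gives
$$S_1U_2\ce\le7\sum_{s=0}^N\ee\big[f_{s,N}^{q+\gamma}(w^{s,N}-w^{s+1,N})\big]
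\le7\,\ee[(f^\ast)^{q+\gamma}w].$$
The set $\{f^\ast>\lambda\}$ is a disjoint union of cells, of levels $(s,N)$,
on each of which the average of $f$ exceeds $\lambda$. By \eqref{e4.1}, the
average of $w$ on each of them is at most $\lambda^{-\gamma}$. Hence
$\ee[w\chi_{\{f^\ast>\lambda\}}]\le\lambda^{-\gamma}\ee\chi_{\{f^\ast>\lambda\}}$.
Integration in $\lambda$ and Doob's inequality yield
$$S_1U_2\ce\ls\ee(f^\ast)^q\ls\ee f^q.$$

Next, $U_1T_2\ce=T_2\ce(N,N+1;\cdot,\cdot)-T_2\ce(0,0;\cdot,\cdot)$. As
$w^{N+1,b}=0$, the first term equals $L\,\ee(f_{N,N}^q-f_{N,0}^q)\le L\,\ee f^q$.
The subtracted term is nonnegative by Jensen's inequality on each cell of
level $(0,t)$. The convexity needed here follows from \eqref{e2.3},
\eqref{e4.1} and Lemma \ref{l3.1}(iii).

{\bf Step 4. Show that $-T_1T_2\ce\ls\ee f^q$.}

In the $(s,t)$ term of $T_1T_2\ce$, the labels are frozen at $a=s+1$ and
$b=t$. Thus, by \eqref{e4.1} and Proposition \ref{p3.1},
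$$-T_1T_2\ce=-\sum_{s,t<N}\ee\,\Box_{s,t}(f,w^{s+1,t})
\ls\sum_{s,t<N}\ee\big[\mathrm P_{s,t}(f)+\mathrm Q_{s,t}(f,w^{s+1,t})\big].$$
The terms $\mathrm P_{s,t}(f)$ are controlled by Lemma \ref{l4.1}. Moreover,
$$\mathrm Q_{s,t}(f,w^{s+1,t})
=H^1_{s,t}f_{s,t}^{2\gamma}\|D^2w^{s+1,t}\|_{s,t}^2
+H^2_{s,t}f_{s,t}^{2\gamma}\|D^1w^{s+1,t}\|_{s,t}^2.$$

For the first summand, fix $s$ and an atom $I$ of level $s$ in $\Omega_1$.
Apply Lemma \ref{l4.2} on $\Omega_2$, taking for $u$, $W$ and $h^t$ the averages
over $I$ of $f$, $w$ and $w^{s+1,t}$. The sequence $(h^t)$ is increasing.
Summing over $I$, we obtain
$$\sum_{t<N}\ee\big[H^1_{s,t}f_{s,t}^{2\gamma}\|D^2w^{s+1,t}\|_{s,t}^2\big]
\ls\ee\max_tH^1_{s,t}.$$
For the second summand, fix $t$ and argue in the same way on $\Omega_1$,
where $w^{s+1,t}$ is decreasing in $s$. The sum over $s$ is then at most
$C\,\ee\max_sH^2_{s,t}$. Another application of Lemma \ref{l4.1} finishes
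this step.

Inserting Steps 2, 3 and 4 into \eqref{e4.4} proves Theorem \ref{t4.1}.
\end{proof}

\section{The two-weight inequality}\label{s5}

We now return to $\rnm$ and prove our main result.

\begin{thm}\label{t5.1}
Let $1\le r<p<\infty$. There exists $C>0$, depending only on $r$, $p$, $A_1$
and $A_2$, such that, for all pairs $(w,v)$ with $[w,v]_{\ca_r}<\infty$ and all
$f\in L^p_v(\rnm)$,
$$\int_{\rnm}(\cm_sf)^p\,w\,dx\le C\,[w,v]_{\ca_r}\int_{\rnm}|f|^p\,v\,dx.$$
\end{thm}

The following restricted weak type estimate is the main step.

\begin{lem}\label{l5.1}
Let $1\le r<p_0<\infty$, let $[w,v]_{\ca_r}\le1$, and let $\cd$ be a dyadic
grid. Then, for all measurable sets $F$ and all $\lambda\in(0,1]$,
$$w(\{\cm_\cd\chi_F>\lambda\})\ls\lambda^{-p_0}\,v(F).$$
\end{lem}

\begin{proof}
Choose $\gamma>0$ and $q\in(1,2)$ with $\gamma\ge r-1$ and $q+\gamma<p_0$. Then
$[w,v]_{\ca_{1+\gamma}}\le1$. We first claim that, if $k\in\zz$ and
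$G\subset\{v\le2^k\}$, then for all $\lambda>0$,
\begin{equation}\label{e5.1}
w(\{\cm_\cd\chi_G>\lambda\})\ls2^k\lambda^{-q-\gamma}|G|.
\end{equation}
Indeed, $\chi_G\le2^{k/\gamma}v^{-1/\gamma}$, so \eqref{e2.2} gives
$\la w\ra_Q\la\chi_G\ra_Q^\gamma\ls2^k$ for all $Q\in\cd$. Let $Q_0\in\cd$ have
both sides of generation $-N$. With normalized Lebesgue measure, the
generations $-N,\dots,N$ form $K$-regular filtrations on the two sides of
$Q_0$. Apply Theorem \ref{t4.1} on $Q_0$ with $f=\chi_G$, multiply by $|Q_0|$,
sum over $Q_0$, and let $N\to\infty$. This gives
$\int(\cm_\cd\chi_G)^{q+\gamma}w\ls2^k|G|$, and \eqref{e5.1} follows.

Now let $v(F)<\infty$. Set $F_k\equiv F\cap\{2^{k-1}<v\le2^k\}$, and let
$F_{\le k}$ and $F_{\ge k}$ be the corresponding unions. The sets $F_k$
partition $F$ up to a null set, and
\begin{equation}\label{e5.2}
\sum_k2^k|F_k|\le\sum_k2^k|F_{\ge k}|\le4v(F).
\end{equation}
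Let $U_k\equiv\{\cm_\cd\chi_{F_{\ge k}}>\lambda/3\}$. By the $L^2$
boundedness of $\cm_\cd$, we have $|U_k|\ls\lambda^{-2}|F_{\ge k}|$. Let $\ell$
be the least positive integer with $2^{-\ell}\le\lambda^2$.

Suppose that $Q\in\cd$ and $|F\cap Q|>\lambda|Q|$. Let $k$ be the largest
integer with $|F_{\ge k}\cap Q|>\lambda|Q|/3$. Then $Q\subset U_k$ and
$|F_{\le k}\cap Q|>2\lambda|Q|/3$. Hence either
$|F_j\cap Q|>\lambda|Q|/(3\ell)$ for some $j\in(k-\ell,k]$, or
$|F_{\le k-\ell}\cap U_k\cap Q|>\lambda|Q|/3$. It follows that
$$\{\cm_\cd\chi_F>\lambda\}\subset
\bigcup_j\Big\{\cm_\cd\chi_{F_j}>\frac\lambda{3\ell}\Big\}\cup
\bigcup_k\Big\{\cm_\cd\chi_{F_{\le k-\ell}\cap U_k}>\frac\lambda3\Big\}.$$
By \eqref{e5.1} and \eqref{e5.2},
\begin{align*}
w(\{\cm_\cd\chi_F>\lambda\})
&\ls\Big(\frac\ell\lambda\Big)^{q+\gamma}\sum_j2^j|F_j|
+\lambda^{-q-\gamma}\sum_k2^{k-\ell}\lambda^{-2}|F_{\ge k}|\\
&\ls\Big(\frac\ell\lambda\Big)^{q+\gamma}v(F).
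\end{align*}
Since $\ell\ls\log(2/\lambda)$ and $q+\gamma<p_0$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t5.1}]
By homogeneity in $w$ and by \eqref{e2.1}, we may assume that
$[w,v]_{\ca_r}\le1$ and replace $\cm_s$ by $\cm_\cd$. Choose $p_0>r$ and
$\epsilon>0$ with $p_1\equiv(1+\epsilon)p_0<p$. Let
$E_j\equiv\{2^j<|f|\le2^{j+1}\}$. For each $i\in\zz$,
$$\cm_\cd f\le2^i+\sum_{j\ge i}2^{j+1}\cm_\cd\chi_{E_j}.$$
At a point where $\cm_\cd\chi_{E_j}\le2^{-(1+\epsilon)(j-i)}$ for all $j\ge i$,
the right-hand side is at most $C_\epsilon2^i$. So Lemma \ref{l5.1} gives
$$w(\{\cm_\cd f>C_\epsilon2^i\})\ls\sum_{j\ge i}2^{p_1(j-i)}v(E_j).$$
Multiply by $2^{ip}$ and sum over $i$. Since $p_1<p$, we obtain
$$\int(\cm_\cd f)^pw\ls\sum_j2^{jp}v(E_j)\le\int|f|^pv,$$
which is the desired estimate.
\end{proof}

\begin{rem}\label{r5.1}
a) If $\cm_s$ is bounded from $L^p_v$ to $L^p_w$, then testing on
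$\chi_R\min\{v^{-1/(p-1)},j\}$ and letting $j\to\infty$ gives
$[w,v]_{\ca_p}<\infty$. Hence, for every pair $(w,v)$,
$$\inf\{p>1:\ \cm_s\text{ is bounded from }L^p_v\text{ to }L^p_w\}
=\inf\{r>1:\ [w,v]_{\ca_r}<\infty\}.$$

b) At $p=r$, even the weak type can fail. Let $n=m=1$,
$w(x)\equiv[(1+|x_1|)(1+|x_2|)]^{r-1}$ and $v\equiv w^2$. On any interval $I$,
the average of $(1+|t|)^{-2}$ is at most $4/\sup_I(1+|t|)$. So
$[w,v]_{\ca_r}<\infty$. For $f=\chi_{[0,1]^2}$, we have
$\cm_sf(x)\gtrsim1/(x_1x_2)$ when $x_1,x_2\ge1$. Therefore
$w(\{\cm_sf>\lambda\})\gtrsim\lambda^{-r}\log(1/\lambda)$ for small $\lambda$.

c) The dilations entered the proof only through Lemma \ref{l2.1}. Since
\cite{hk} provides such systems of cubes in any space of homogeneous type,
Theorem \ref{t5.1} holds on the product of any two such spaces.
\end{rem}

\section{Applications}\label{s6}

The first application is the inequality \eqref{e1.2}.

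\begin{thm}\label{t6.1}
Let $p\in(1,\infty)$. There exists $C>0$, depending only on $p$, $A_1$ and
$A_2$, such that, for every weight $w$ and every measurable function $f$,
$$\int_{\rnm}(\cm_sf)^p\,w\,dx\le C\int_{\rnm}|f|^p\,\cm_sw\,dx.$$
\end{thm}

\begin{proof}
We may assume that $w$ is not zero almost everywhere, so that $\cm_sw>0$.
On each rectangle $R$ we have $\cm_sw\ge\la w\ra_R$. Thus
$[w,\cm_sw]_{\ca_1}\le1$, and Theorem \ref{t5.1} applies with $r=1$.
\end{proof}

For a single weight $w$ and $r<p$, iterating the one-parameter estimate
bounds the norm of $\cm_s$ on $L^p_w$ by $C[w]_{\ca_r}^{2/p}$. The next result
shows that the second parameter does not increase the exponent.

\begin{cor}\label{c6.1}
Let $1\le r<p<\infty$. Then
$\|\cm_sf\|_{L^p_w}\ls[w]_{\ca_r}^{1/p}\|f\|_{L^p_w}$ for all $w$ with
$[w]_{\ca_r}<\infty$, and the exponent $1/p$ cannot be lowered.
\end{cor}

\begin{proof}
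The estimate is Theorem \ref{t5.1} with $v=w$. For the second assertion,
let $\rho$ and $B_k$ be associated with $A_1$, let $B'$ be a dilated ball for
$A_2$, and put $w(x)\equiv\rho(x_1)^{\delta-1}$ with $\delta\in(0,1/2)$. A
dilated ball $y+B_k$ either lies in $B_{k+k_0}$, for a fixed integer $k_0$, or
has $\rho$ comparable to a constant on it. Summing over the sets
$B_{j+1}\setminus B_j$ gives $[w]_{\ca_r}\le[w]_{\ca_1}\ls1/\delta$, as well
as $w(B_0\times B')\gtrsim1/\delta$. For
$f\equiv\chi_{(B_1\setminus B_0)\times B'}$, we have $\|f\|_{L^p_w}\ls1$ and
$\cm_sf\gtrsim1$ on $B_0\times B'$. So the norm of $\cm_s$ on $L^p_w$ is at
least a constant times $\delta^{-1/p}$. Letting $\delta\to0$ finishes the
proof.
\end{proof}

Finally, we extend the vector-valued inequality of
\cite[Proposition 2.2(ii)]{blyz}, in the range $q\ge p$, to pairs of weights.
In particular, it holds for $v=\cm_sw$ with $w$ arbitrary.

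\begin{cor}\label{c6.2}
Let $1\le r<p\le q<\infty$ and $[w,v]_{\ca_r}<\infty$. Then, for all sequences
$\{f_j\}_j$ of measurable functions,
$$\Big\|\Big[\sum_j(\cm_sf_j)^q\Big]^{1/q}\Big\|_{L^p_w}
\ls[w,v]_{\ca_r}^{1/p}\,\Big\|\Big[\sum_j|f_j|^q\Big]^{1/q}\Big\|_{L^p_v}.$$
\end{cor}

\begin{proof}
Let $h\equiv(\sum_j|f_j|^q)^{1/q}$, which we may assume to be in $L^p_v$. Put
$\theta\equiv p/q$ and $g_j\equiv h(|f_j|/h)^{q/p}$, with $g_j\equiv0$ where
$h=0$. Then $\sum_jg_j^p=h^p$ and $|f_j|=g_j^\theta h^{1-\theta}$. By
H\"older's inequality on each rectangle,
$\cm_sf_j\le(\cm_sg_j)^\theta(\cm_sh)^{1-\theta}$. A second use of H\"older's
inequality gives
$$\int\Big[\sum_j(\cm_sf_j)^q\Big]^{p/q}w
\le\Big[\sum_j\int(\cm_sg_j)^pw\Big]^\theta
\Big[\int(\cm_sh)^pw\Big]^{1-\theta}.$$
By Theorem \ref{t5.1}, the right-hand side is at most
$C[w,v]_{\ca_r}\int h^pv$. This proves Corollary \ref{c6.2}.
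\end{proof}

\end{document}
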